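\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[On finite time blow up for polyharmonic map heat flows]{On finite time blow up for the critical biharmonic and polyharmonic map heat flows into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

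\begin{abstract}
We prove that every equivariant solution of the extrinsic biharmonic map heat flow from $B^4$ to $S^4$ whose boundary angle is clamped above $\pi$ blows up in finite time, and that the value $\pi$ cannot be lowered. Every equivariant finite time singularity consists of one bubble of scale $c(T-t)+O((T-t)^{9/8})$, with $c\neq0$ for an open set of data. We also obtain finite time blow up for the polyharmonic flow of every order $m\geq2$ from the round $S^{2m}$ to itself. The method adapts the splitting into resonant and non-resonant parts which Krieger and Miao used for Wave Maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact Riemannian manifold and $m\geq1$ an integer. The extrinsic polyharmonic energy of a map $u:M\to S^n\subset\R^{n+1}$ is
\[
E(u)=\int_M|\Delta^{m/2}u|^2,
\]
where $\Delta^{m/2}$ stands for $\nabla\Delta^{(m-1)/2}$ if $m$ is odd. Its gradient flow is
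\begin{equation}\label{flow}
\partial_tu=-\big((-\Delta)^mu\big)^\top,
\end{equation}
with $\top$ the projection onto $T_uS^n$. If $M$ has a boundary, then $u$ and its first $m-1$ normal derivatives are held fixed there. Solutions satisfy
\begin{equation}\label{diss}
E(u(t))+2\int_0^t\|\partial_tu\|_{L^2}^2\,dt'=E(u_0).
\end{equation}
The problem is \emph{critical} when $\dim M=2m$. We take for granted the standard local theory of this semilinear parabolic system: smooth data have a unique solution on a maximal interval $[0,T)$, which is smooth for $t>0$. In the critical dimension it belongs to $C([0,T);H^{2m})$, and $T<\infty$ forces $\|u(t)\|_{H^{2m}}\to\infty$.

For $m=1$, \eqref{flow} is the harmonic map heat flow of surfaces. Struwe \cite{St} constructed global weak solutions with finitely many singular points. Chang, Ding and Ye \cite{CDY} showed that such points do occur, for equivariant maps from the disc to $S^2$ with boundary angle larger than $\pi$. The stable rate $(T-t)/|\log(T-t)|^2$ was predicted in \cite{BHK} and established by Rapha\"el and Schweyer \cite{RS}. That only one bubble forms is due to van der Hout \cite{vdH}, see also \cite{Kim}.

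For $m\geq2$ the analogue of Struwe's theory was developed by Lamm \cite{La}, Gastel \cite{Ga} and Wang \cite{Wa}. The flow is globally smooth below the critical dimension, and it has at most finitely many singular times in the critical dimension. The barriers of \cite{CDY} are no longer available, and we know of two results on the formation of singularities, both for $m=2$. Liu and Yin \cite{LY} obtained finite time blow up by a topological argument, for a target manifold built for that purpose. For the round sphere, Cooper \cite{Co} studied equivariant maps $B^4\to S^4$. He classified the bubbles, proved that there is no stationary solution with vanishing normal derivative if the boundary angle is sufficiently large, and concluded that the flow then blows up in finite \emph{or infinite} time. To our knowledge it has remained open whether the flow into a round sphere can blow up in finite time, for any $m\geq2$, and no blow up rate has been determined.

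In this paper we settle this question. From now on $n=2m\geq4$. We call $u$ \emph{equivariant} if
\[
u(t,x)=\Big(\frac xr\sin\psi(t,r),\,\cos\psi(t,r)\Big),\qquad r=|x|,\qquad\psi(t,0)=0,
\]
where $x$ is a stereographic coordinate if $M$ is a sphere. The flow preserves this form. It has the static solutions
\[
Q_\lambda(r)=2\arctan(r/\lambda)
\]
on $\R^n$. For $m=2$ and $M=B^4$, the boundary data are the two numbers $a=\psi(t,1)$ and $a_1=\partial_r\psi(t,1)$.

\begin{theorem}\label{thm1}
Let $m=2$ and $M=B^4$. If $|a|>\pi$ and $aa_1\leq0$, then every smooth equivariant datum $u_0$ leads to blow up in finite time, and
\[
T\leq C(E(u_0))\,(|a|-\pi)^{-2}.
\]
On the other hand, for each $|a|<\pi$ there is a smooth equivariant stationary solution with $a_1=0$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $m=2$ and $M=B^4$, and let $u$ be any equivariant solution with $T<\infty$. Put $\lambda(t)=2/\partial_r\psi(t,0)$. Then $\|\partial_tu\|_{L^2}$ stays bounded, and there are constants $C,c$ such that, as $t\to T$,
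\[
|\psi(t,r)-Q_{\lambda(t)}(r)|\leq Cr^2,\qquad\lambda(t)=c\,(T-t)+O\big((T-t)^{9/8}\big).
\]
In particular $\|\nabla u(t)\|_{L^\infty}\gtrsim(T-t)^{-1}$. Among the smooth equivariant data with $(a,a_1)=(\pi,0)$, there is a non-empty open set for which $T<\infty$ and $c>0$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $m\geq2$, let $M$ be the round sphere $S^{2m}$, and let $\eta>0$. There is a non-empty open set of smooth equivariant maps $u_0:S^{2m}\to S^{2m}$ of degree one, with $E(u_0)<(2m)!\,|S^{2m}|+\eta$, for which $T<\eta$.
\end{theorem}

\begin{remark}
The number $(2m)!\,|S^{2m}|$ is the energy of one bubble. Maps which depend only on the first factor of $S^{2m}\times N$, with $N$ closed, give finite time blow up in every dimension $\geq2m$, and into every $S^k$ with $k\geq2m$. Openness refers to the $C^\infty$ topology within the equivariant class. We make no claim about non-equivariant perturbations, or about the exact rate when $c=0$.
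\end{remark}

\section{Outline of paper}

The linearization at $Q_\lambda$ has the zero energy resonance $\sin Q_\lambda$, which is annihilated by a first order operator $\calD$. This is the operator which appears for co-rotational Wave Maps in \cite{RR,BKT}. Our starting point is the way Krieger and Miao \cite{KM} use it. They estimate $\calD$ applied to the perturbation, which does not see the resonance. They recover the perturbation by integrating from $r=0$, and treat the coefficient of the resonance by a separate scalar equation. We borrow this idea but none of their results.

Section 3 rewrites the biharmonic equation in terms of a nonlinear version of $\calD$. In Section 4 we combine this with the Hamiltonian of the stationary problem, which was also used in \cite{Co}. The resulting second order equation obeys a maximum principle, although the flow does not. Two integrations from the origin then bound $\psi-Q_\lambda$ uniformly in $\lambda$. This gives the blow up in Theorem~\ref{thm1}, and in Section 5 a bound for $\partial_tu$ up to time $T$.

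The resonant part is studied with the test functions of Section 6. In Section 7, which is independent of Sections 4 and 5, we show that the sign condition $\lambda>0$ yields a differential inequality of the kind used by Kaplan \cite{Ka}. This works for every $m\geq2$. In Section 8 we test against a half-integral of the biharmonic heat kernel and obtain the law for $\lambda(t)$. Non-local laws of a related type occur in \cite{DPW}. The theorems are deduced in Section 9.

\section{The equivariant problem and its first order structure}

\subsection{The linearization for arbitrary order}
Put $s=\log r$. A prime denotes $\partial_s$, and Lebesgue and Sobolev norms of functions of $r$ are taken in the variable $s$. We write
\[
\la f,g\ra=\int fg\,ds,\qquad\la f,g\ra_*=\int fg\,r^n\,ds,\qquad\|f\|_*^2=\la f,f\ra_*.
\]
If $Y$ is a spherical harmonic of degree $\ell$, then on $\R^n$
\[
r^n(-\Delta)^m(fY)=(P_\ell f)Y,\qquad P_\ell=\prod_{j=0}^{m-1}\big((\ell+2j)^2-\partial_s^2\big).
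\]
On a flat domain, \eqref{flow} therefore becomes
\begin{equation}\label{eq}
r^n\partial_t\psi=-\calT(\psi),\qquad\calT(\psi)=\cos\psi\,P_1\sin\psi-\sin\psi\,P_0\cos\psi.
\end{equation}

The sphere of radius $R$ has the metric $g=\Omega^2|dx|^2$ with $\Omega=(1+r^2/4R^2)^{-1}$. We shall use the classical identity (see \cite{Be})
\begin{equation}\label{gjms}
\calP:=\Omega^{-n}(-\Delta_{\R^n})^m=\prod_{k=0}^{m-1}\big(-\Delta_g+k(n-1-k)R^{-2}\big).
\end{equation}
For $R=1$ the eigenvalues of $\calP$ are $\ell(\ell+1)\cdots(\ell+n-1)$, and $Q_2$ is the identity map. Let $Q=Q_\lambda$ and
\[
\phi=|\sin Q|=\frac{2|\lambda|r}{r^2+\lambda^2},\qquad\calD=\partial_s-\cos Q,\qquad\text{so that}\quad\calD\phi=0.
\]
By \eqref{gjms} and scaling, $P_1\sin Q=n!\,\phi^n\sin Q$ and $P_0\cos Q=n!\,\phi^n\cos Q$. Hence $\calT(Q)=0$, and $\calT(Q+v)=\calL v+N(v)$ with the linear part
\begin{equation}\label{L}
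\calL v=\cos Q\,P_1(v\cos Q)+\sin Q\,P_0(v\sin Q)-n!\,\phi^nv.
\end{equation}
Scale invariance gives $\calL\phi=0$. The operator $\calL-P_1$ has order at most $2m-1$, and its coefficients and their derivatives are $O(\phi^2)$.

\subsection{The biharmonic case}
Let $m=2$, and abbreviate $\sn=\sin\psi$, $\cs=\cos\psi$. Then
\begin{equation}\label{T2}
\calT(\psi)=\psi''''-(4+6\cs^2+6\psi'^2)\psi''+6\sn\cs\,\psi'^2+9\sn\cs.
\end{equation}
This is half the variational derivative of $\int I\,ds$, where
\[
I=\psi''^2+\psi'^4+(4+6\cs^2)\psi'^2+9\sn^2.
\]
We introduce three quantities which vanish on every $Q_\lambda$:
\[
w=\psi'-\sn,\qquad z=w'+\cs w=\psi''-\sn\cs,\qquad p=\psi'^2-\sn^2.
\]
The linearization of $w$ at $Q$ is $\calD$. Finally, put
\[
A=5+4\cs^2+6\psi'^2,\qquad B=4+\tfrac12\sn^2+\tfrac32\psi'^2,\qquad H=\psi'z'-\tfrac12z^2-\sn\cs\,z-Bp.
\]

\begin{lemma}
We have $p'=2\psi'z$ and
\begin{align}
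\calT&=z''-Az-4\sn\cs\,p,\qquad H'=\psi'\calT,\label{zeq}\\
I&=z^2+p^2+8w^2+(2\sn\cs\,\psi'-16\cs)'.\label{bog}
\end{align}
At a point where $\psi'=0$,
\begin{equation}\label{turn}
\psi''^2=9\sn^2-2H.
\end{equation}
\end{lemma}

\begin{proof}
For the first identity in \eqref{zeq}, insert $z''=\psi''''-(2\cs^2-1)\psi''+4\sn\cs\,\psi'^2$ and $\psi''=z+\sn\cs$ into \eqref{T2}. Since $B=4+2\sn^2+\frac32p$, we next find
\[
H'=\psi'z''-\psi'z\,(2\cs^2+7+4\sn^2+6p)-4\sn\cs\,\psi'p,
\]
and the bracket equals $A$. The remaining identities follow by expanding.
\end{proof}

\section{Bounds for the non-resonant part}

In this section and the next $m=2$, and $\psi$ describes a smooth equivariant map $u$ on the closed unit ball, so that $s\leq0$. Constants depend only on an upper bound for $E(u)$. The $H^2$ norm of $u$ is bounded by the elliptic estimate for $\Delta$. Moreover
\[
r^2|\nabla u|^2=\psi'^2+3\sn^2,\qquad r^2|(\Delta u)^\top|=|\psi''+2\psi'-3\sn\cs|.
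\]
Hardy's inequality for $\nabla u$ thus bounds $\sn,\psi',\psi''$ in $L^2$. In particular $\int|\sn\psi'|\,ds\leq C$, and we obtain
\begin{equation}\label{apriori}
\|\sn\|_{L^2}+\|\psi'\|_{H^1}+\|\psi\|_{L^\infty}+\|\psi'\|_{L^\infty}\leq C.
\end{equation}
As $\psi$ is smooth and odd in $r$, both $w$ and $z$ are $O(r^3)$ at the origin. Set
\[
\delta=\|r^{-2}\calT(\psi)\|_{L^2}.
\]
Along the flow, $\delta=\|\partial_t\psi\|_*$. Since $H(-\infty)=0$, \eqref{zeq} and \eqref{apriori} give
\begin{equation}\label{Hbound}
|H|\leq C\delta r^2.
\end{equation}

\begin{lemma}\label{max}
Write $z_\pm=\max(\pm z,0)$. For $s\leq s_*\leq0$ we have
\[
\pm z(s)\leq\big(z_\pm(s_*)e^{-2s_*}+C\delta\big)e^{2s}.
\]
\end{lemma}

\begin{proof}
We claim that at each point
\begin{equation}\label{lin}
z''=bz'+\mu z+\calT+f,\qquad\mu-2|b|\geq\tfrac{19}4,\qquad|b|+\mu\leq C,\qquad|f|\leq|H|.
\end{equation}
Where $|z|\geq2$, take $b=f=0$ and $\mu=A+4\sn\cs\,p/z$. This is admissible because
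\[
|4\sn\cs\,p/z|\leq\psi'^2+2|\cs|\leq\psi'^2+4\cs^2+\tfrac14.
\]
Where $|z|<2$, use the definition of $H$ to eliminate $p$ from \eqref{zeq}. This gives
\[
b=\frac{4\sn\cs\,\psi'}B,\qquad\mu=A-\frac{4\sn\cs}B\Big(\frac z2+\sn\cs\Big),\qquad f=-\frac{4\sn\cs\,H}B.
\]
As $B\geq4$, we have $2|b|\leq\cs^2+\psi'^2$ and $|\mu-A|\leq|\cs|+\cs^2\leq\frac14+2\cs^2$. The claim follows.

Let $F(s)=\int_{-\infty}^s(s-\sigma)\calT\,d\sigma$. By Cauchy--Schwarz, $|F|+|F'|\leq\delta r^2$. By \eqref{Hbound} and \eqref{lin}, the function $Z=z-F$ satisfies $|Z''-bZ'-\mu Z|\leq C_1\delta r^2$. Put
\[
K=z_+(s_*)e^{-2s_*}+(2C_1+1)\delta,\qquad Y=Z-Kr^2.
\]
Then $Y''-bY'-\mu Y\geq(\frac34K-C_1\delta)r^2\geq0$, so $Y$ has no positive interior maximum. Since $Y(-\infty)=0$ and $Y(s_*)\leq0$, we get $Y\leq0$ for $s\leq s_*$. The bound for $-z$ follows upon replacing $\psi$ by $-\psi$.
\end{proof}

\begin{lemma}\label{invert}
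If $K\geq0$ and $z\leq Kr^2$ for $s\leq s_*$, then $w\leq Kr^2$ and $\psi\leq\pi+Kr^2$ for $s\leq s_*$.
\end{lemma}

\begin{proof}
Since $w=O(r^3)$ and $|\cs|\leq1$, we may integrate $w'+\cs w=z$ from $-\infty$:
\[
w(s)=\int_{-\infty}^se^{-\int_\sigma^s\cs}\,z(\sigma)\,d\sigma\leq\int_{-\infty}^se^{s-\sigma}Ke^{2\sigma}\,d\sigma=Ke^{2s}.
\]
Where $\psi\geq\pi$, this gives $(\psi-\pi)'\leq(\psi-\pi)+Ke^{2s}$. Integrate from the last preceding point at which $\psi=\pi$.
\end{proof}

As in \cite{KM}, the resonant parameter is read off at the origin. We put $\lambda=2/\partial_r\psi(0)$, allowing negative values as well as $\lambda=\infty$, for which $Q_\infty=0$.

\begin{proposition}\label{static}
(i) If $\psi'(\beta)=0$ and $\psi''(\beta)\leq0$ for some $\beta\leq0$, then $\psi(\beta)\leq\pi+C\delta$.

(ii) The function $v=\psi-Q_\lambda$ satisfies $|v|+|v'|+|v''|\leq C(1+\delta)r^2$.
\end{proposition}

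\begin{proof}
(i) The two lemmas give $\psi(\beta)-\pi\leq z_+(\beta)+C\delta$. If $\pi\leq\psi(\beta)\leq\frac{3\pi}2$, then $z(\beta)=\psi''-\sn\cs\leq0$ and we are done. If $\psi(\beta)>\frac{3\pi}2$, we use \eqref{turn} and $\psi''(\beta)\leq0$ to find, at $\beta$,
\[
z\leq-3|\sn|+\sqrt{2|H|}+|\sn|\leq\tfrac12+|H|\leq\tfrac13(\psi(\beta)-\pi)+C\delta.
\]
The claim follows in this case too.

(ii) By \eqref{zeq} and \eqref{apriori}, $z$ and $z''$ are bounded by $C(1+\delta)$ in $L^2(-1,0)$. Hence $|z(0)|\leq C(1+\delta)$. The two lemmas, applied to $\pm\psi$, give $|z|,|w|\leq Kr^2$ with $K=C(1+\delta)$. Now $v'=\sin\psi-\sin Q_\lambda+w$, so $|v'|\leq|v|+Kr^2$. Our choice of $\lambda$ ensures $v=O(r^3)$, and integration from $-\infty$ yields $|v|\leq Kr^2$. Finally $|v''|\leq|z|+|v|$.
\end{proof}

\section{Control of the velocity up to the blow up time}

Let $\zeta\in H^2(-\infty,0)$ with $\zeta(0)=\zeta'(0)=0$. The quadratic form of the linearization of $\calT$ at $\psi$ is
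\[
q_\psi(\zeta)=\int\Big[\zeta''^2+(4+6\cs^2+6\psi'^2)\zeta'^2-24\sn\cs\,\psi'\zeta\zeta'+(9-6\psi'^2)\cos(2\psi)\,\zeta^2\Big]ds.
\]

\begin{lemma}\label{second}
We have $q_\psi(\zeta)\geq-C(1+\delta^2)\|\zeta\|_*^2$.
\end{lemma}

\begin{proof}
Let $Q=Q_\lambda$ be as in Proposition~\ref{static}. Expanding \eqref{bog} to second order at $Q$, we obtain
\begin{equation}\label{qQ}
q_Q(\zeta)=\int\Big[\big((\calD\zeta)'+\cos Q\,\calD\zeta\big)^2+(8+4\phi^2)(\calD\zeta)^2\Big]ds\geq\tfrac12\|\calD\zeta\|_{H^1}^2.
\end{equation}
The gradients of the coefficients of $q_\psi$ with respect to $(\psi,\psi')$ are $O(|\sn|+|\psi'|)$. With $K=1+\delta$, Proposition~\ref{static}(ii) therefore gives
\[
|q_\psi(\zeta)-q_Q(\zeta)|\leq C\int\omega\,(\zeta^2+\zeta'^2)\,ds,\qquad\omega=\min\big(1,\,Kr^2\phi+K^2r^4\big).
\]
Extend $\zeta$ by zero to $s>0$. Let $\theta>0$ be small and put $\rho=(\theta/K)^{1/2}$.

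On $r\geq\rho$ we interpolate $\zeta'$ between $\zeta$ and $\zeta''$, using $|\zeta''|\leq|(\calD\zeta)'|+|\zeta'|+|\zeta|$. This gives
\[
\int_{r\geq\rho}(\zeta^2+\zeta'^2)\,ds\leq\theta\|\calD\zeta\|_{H^1}^2+C_\theta\,\rho^{-4}\|\zeta\|_*^2.
\]

On $r\leq\rho$ we have $\omega\leq\theta\big((r/\rho)^2\phi+(r/\rho)^4\big)$ and $\zeta'^2\leq2(\calD\zeta)^2+2\zeta^2$. Pick $s_1\in[\log\rho,\log\rho+1]$ with $\zeta(s_1)^2\leq\rho^{-4}\|\zeta\|_*^2$. Solving $\zeta'=\zeta\cos Q+\calD\zeta$ backwards from $s_1$, we get
\[
\zeta^2\leq C(\rho/r)^2\big(\|\calD\zeta\|_{L^2}^2+\rho^{-4}\|\zeta\|_*^2\big),\qquad r\leq\rho.
\]
Since $\int\phi\,ds\leq\pi$, this region contributes at most $C\theta(\|\calD\zeta\|_{L^2}^2+\rho^{-4}\|\zeta\|_*^2)$. Now fix $\theta$ so small that \eqref{qQ} absorbs the terms containing $\calD\zeta$.
\end{proof}

\begin{proposition}\label{velocity}
Every equivariant solution on $B^4$ satisfies $\delta(t)\leq\delta(0)e^{C(1+t)}$. If $T<\infty$, then $\lambda(t)\to0$ as $t\to T$.
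\end{proposition}

\begin{proof}
Differentiating \eqref{eq} in time gives
\[
\frac d{dt}\delta^2=-2q_\psi(\partial_t\psi)\leq C(1+\delta^2)\delta^2.
\]
By \eqref{diss} we have $\int\delta^2dt\leq C$, so Gronwall's lemma gives the first claim.

Suppose that $T<\infty$ and that $1/\lambda$ is bounded along a sequence $t_j\to T$. By Proposition~\ref{static}(ii), $\nabla u(t_j)$ is bounded in $L^\infty$. The equation and $|u|=1$ imply
\[
|\Delta^2u|\leq|\partial_tu|+C|\nabla^2u|^2+C|\nabla u||\nabla^3u|.
\]
Moreover $\|\nabla^2u\|_{L^4}^2\leq C\|\nabla u\|_{L^\infty}\|u\|_{H^3}$. Thus $\|u(t_j)\|_{H^4}\leq C'(1+\|u(t_j)\|_{H^3})$ with $C'$ independent of $j$. By interpolation $u(t_j)$ is bounded in $H^4$, which contradicts $T<\infty$.
\end{proof}

\section{Test functions adapted to the resonance}

Let $m\geq2$ be arbitrary again, and let $\lambda>0$. Fix a smooth cutoff $\chi(r)$ which equals $1$ for $r\leq\frac14$ and $0$ for $r\geq\frac12$. Put
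\[
\nu=\frac{\lambda^2}{r^2+\lambda^2},\qquad\text{so that}\quad\frac{1-\nu}r=\frac\phi{2\lambda}.
\]
Multiplication by $1-\nu$ thus turns $r^{-1}$ into a multiple of the resonance. We note that
\begin{equation}\label{nu}
\phi^2\leq4\nu,\qquad\nu r=\tfrac12\lambda\phi\leq\lambda,\qquad\|\nu r\|_{L^2}\leq C\lambda,\qquad|\pi-Q_\lambda-2\lambda/r|\leq2\lambda^2/r^2.
\end{equation}

\begin{lemma}\label{comm}
For every smooth function $g$ we have
\[
\big|\calL\big((1-\nu)g/r\big)-P_1(g/r)\big|\leq C\,\frac\nu r\sum_{j=1}^{2m}|\partial_s^jg|.
\]
\end{lemma}

\begin{proof}
Since $\calL((1-\nu)/r)=0$ and $P_1(1/r)=0$, Leibniz' rule leaves only terms in which $g$ is differentiated. In these terms we use that the derivatives of $\nu/r$ are $O(\nu/r)$, and that the coefficients of $\calL-P_1$ are $O(\nu)$.
\end{proof}

Call $h(y)$ \emph{admissible} if for all $j,N\geq0$ we have $(y\partial_y)^j(h-h(0))=O(y^2)$ for $y\leq1$, and $(y\partial_y)^jh=O(y^{-N})$ for $y\geq1$.

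\begin{lemma}\label{kernel}
Let $k$ be a smooth positive radial function on $\R^{n+2}$ such that $k-|\xi|^{-n}$ is a symbol of order $-2n$ on $|\xi|\geq1$. Let $\check k$ be its inverse Fourier transform. Then $h=r^2\check k$ is admissible, and $\int_0^\infty h\,r^{n-3}dr>0$.
\end{lemma}

\begin{proof}
The function $|\xi|^{-n}$ is the Fourier transform of $c_n|x|^{-2}$ with $c_n>0$. Since $2n>n+2$, all the functions $(\xi\cdot\nabla)^j(k-|\xi|^{-n})$ are integrable. Hence $(x\cdot\nabla)^j(\check k-c_n|x|^{-2})$ is bounded for every $j$. Rapid decay at infinity holds because $k$ is a symbol. By Parseval's identity, the integral is a positive multiple of $\int k|\xi|^{-n}d\xi$.
\end{proof}

The dimension $n+2$ enters through the identity
\begin{equation}\label{lift}
P_1(rf)=r^{n+1}(-\Delta_{\R^{n+2}})^mf\qquad\text{for radial }f\text{ and }r>0.
\end{equation}

\section{A blow up criterion for arbitrary order}

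Here $M$ is the sphere of radius $R$, or else the ball of radius $R$ with the boundary values of the constant map $-e_{n+1}$. In the second case we set $\Omega=1$ and extend $\psi$ by $\pi$. In both cases we consider $\psi\in Q+H^m(\R)$, and put
\[
\calE(\psi)=\la P_1\sin\psi,\sin\psi\ra+\la P_0\cos\psi,\cos\psi\ra.
\]
The derivative of $\calE$ is $2\calT$. The quantity $|S^{n-1}|\,\calE(\psi)$ equals $E(u)$ on the ball and $\int u\cdot\calP u$ on the sphere. In particular $|S^{n-1}|\,\calE(Q)=n!\,|S^n|$.

\subsection{Linear and nonlinear estimates}
The next two lemmas are invariant under translation in $s$, so their constants do not depend on $\lambda$.

\begin{lemma}\label{coer}
If $\la v,\phi^{n+1}\ra=0$ and the respective norms of $v$ are finite, then
\[
\la\calL v,v\ra\geq c\|v\|_{H^m}^2,\qquad\|r^{-1/2}v\|_{H^m}\leq C\|r^{-1/2}\calL v\|_{H^{-m}}.
\]
\end{lemma}

\begin{proof}
We use the first eigenvalue of the sphere, in the manner of Hersch \cite{He}. Take $\lambda=2$, and view $V=v\,(\frac xr\cos Q,-\sin Q)$ as an $\R^{n+1}$-valued tangent field on the unit sphere. By \eqref{gjms} and \eqref{L},
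\[
|S^{n-1}|\la\calL v,v\ra=\int_{S^n}V\cdot(\calP-n!)V.
\]
The orthogonality condition says that $V$ has mean zero. Hence the right side is non-negative, and it vanishes only if $V$ is the restriction of a linear map. An equivariant tangent field of this kind is zero. Since $P_1$ is coercive and $\calL-P_1:H^m\to H^{-m}$ is compact, the first estimate follows.

The symbol of $r^{-1/2}P_1r^{1/2}$ has no real zero. So $P_1:r^{1/2}H^m\to r^{1/2}H^{-m}$ is invertible, and $\calL$ is a compact perturbation of it. It thus suffices to show that $\calL v=0$ implies $v=0$. If $\calL v=0$, then $P_1v=(P_1-\calL)v\in H^{-m}$. Hence $v$ differs from an element of $H^m$ by a combination of odd powers of $r$. As $|v|\leq Cr^{1/2}$, this combination vanishes, and the first estimate gives $v=0$.
\end{proof}

\begin{lemma}\label{nonlin}
If $\|v\|_{H^m}\leq1$ and $\gamma\in\{0,\frac12\}$, then
\[
\|r^{-\gamma}N(v)\|_{H^{-m}}\leq C\|v\|_{H^m}\|r^{-\gamma}v\|_{H^m},\qquad|\la N(v),X\ra|\leq C\|r^{-1/2}v\|_{H^m}^2\|rX\|_{W^{m,\infty}}.
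\]
\end{lemma}

\begin{proof}
After integration by parts, the density of $\calE$ is a polynomial in $\sin\psi,\cos\psi,\psi',\dots,\psi^{(m)}$, of degree two in $\psi^{(m)}$. Taylor's formula gives
\[
\la N(v),X\ra=\frac12\int_0^1(1-\theta)\,\calE'''(Q+\theta v)[v,v,X]\,d\theta.
\]
Each term here contains one derivative of order $\leq m$ of each of $v,v,X$, and at most two factors of order exactly $m$. Distribute the weights, whose product is $1$, over $v,v,X$. Place two factors in $L^2$, including those of order $m$, and the others in $L^\infty$ by Sobolev embedding. For the second estimate, the factor coming from $X$ is always placed in $L^\infty$.
\end{proof}

\subsection{The differential inequality}
Apply Lemma~\ref{kernel} to $k=(1+|\xi|^n)^{-1}$, and put $\Psi=h/r$. By \eqref{lift},
\begin{equation}\label{Psi}
P_1\Psi=-r^n\Psi,\qquad\la r^{-1},\Psi\ra_*>0,\qquad\|\Psi\|_*<\infty.
\end{equation}
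The last property uses $m\geq2$. With $\chi_R=\chi(\cdot/R)$, define
\[
\calM(t)=\la\pi-\psi(t),\,\Omega^n\chi_R\Psi\ra_*.
\]

\begin{proposition}\label{criterion}
For every $A_*\geq1$ there are $T_*,\eps_*>0$ with the following property. Let $\eps\leq\eps_*$ and $R\geq\eps^{-2}$, and let $u_0$ be smooth and equivariant. Assume that for some $\lambda_0$
\[
0<\lambda_0<A_*\eps,\qquad\|\psi_0-Q_{\lambda_0}\|_{H^m}<A_*\eps,\qquad\calM(0)<-\eps/2.
\]
On the sphere, assume also $\|u_0+e_{n+1}\|_{L^2(M)}<A_*$. Then $T\leq T_*$.
\end{proposition}

\begin{proof}
Suppose $T>T_*$, and work on $[0,T_*]$. Constants $C,C_1$ depend only on $m$ and $A_*$, while $C_*$ may also depend on $T_*$. We choose $T_*$ at the end in terms of $C_1$, and then take $\eps_*$ small. In this proof $\delta^2=\la\partial_t\psi,\Omega^n\partial_t\psi\ra_*$, and $\lambda$ is fixed by modulation. That is, as long as $\psi(t)$ is close to the family of bubbles in $H^m$, the implicit function theorem gives a continuous decomposition
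\[
\psi=Q_\lambda+v,\qquad\lambda>0,\qquad\la v,\phi^{n+1}\ra=0,
\]
with $\lambda(0)+\|v(0)\|_{H^m}\leq C\eps$.

\emph{(1) Energy bounds.} On the sphere, \eqref{gjms} shows that
\[
\calP-(-\Delta_g)^m=\sum_{j=1}^{m-1}c_jR^{-2(m-j)}(-\Delta_g)^j,\qquad c_j>0.
\]
By \eqref{diss} we have $\|u+e_{n+1}\|_{L^2}\leq C_*$. Interpolation then gives
\[
0\leq|S^{n-1}|\,\calE(\psi)-E(u)\leq C\sum_{j=1}^{m-1}\big(R^{-n}\|u+e_{n+1}\|_{L^2}^2\big)^{1-j/m}E(u)^{j/m}\leq C_*R^{-2}\leq\eps^2.
\]
On the ball the difference is zero. In both cases \eqref{diss} yields $\calE(\psi(t))+2\int_0^t\delta^2\leq\calE(Q)+C\eps^2$. On the other hand,
\[
\calE(\psi)=\calE(Q)+\la\calL v,v\ra+O(\|v\|_{H^m}^3).
\]
By Lemma~\ref{coer} and continuity, the decomposition persists on $[0,T_*]$, and
\begin{equation}\label{small}
\|v\|_{H^m}\leq C\eps,\qquad\int_0^{T_*}\delta^2\,dt\leq C\eps^2.
\end{equation}

\emph{(2) The size of $\lambda$.} Write
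\begin{equation}\label{split}
\calM=J(\lambda)-\la v,\Omega^n\chi_R\Psi\ra_*,\qquad J(\lambda)=\la\pi-Q_\lambda,\Omega^n\chi_R\Psi\ra_*.
\end{equation}
By \eqref{nu}, $J(\lambda)=2\lambda\la r^{-1},\Psi\ra_*+O(\lambda^2+\lambda R^{-2})$. As long as $\lambda$ stays below a small fixed constant, we thus have
\begin{equation}\label{lower}
J(\lambda)\geq c\lambda>0,\qquad\calM\geq c\lambda-C_1\eps.
\end{equation}
Also $|\calM|\leq C_*\eps$, because $|\frac d{dt}\calM|\leq C\delta$. By continuity, $\lambda\leq C_*\eps$ and \eqref{lower} hold on all of $[0,T_*]$.

\emph{(3) Decay of $v$ towards the origin.} For $r<R$ the flow reads
\[
\Omega^nr^n\partial_t\psi=-\calT(\psi)+\calS.
\]
On the ball $\calS=0$. On the sphere $\calS=(r/R)^2(\cos\psi\,A_1\sin\psi-\sin\psi\,A_0\cos\psi)$. Here $A_0,A_1$ are differential operators in $s$ of order $2m-2$, whose coefficients are bounded with all derivatives on $r\leq R$, uniformly in $R$, and $A_0$ annihilates constants. Hence
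\begin{equation}\label{S}
|\la\calS,X\ra|\leq CR^{-2}\|r^2X\|_{H^m}\qquad\text{for }X\text{ supported in }r\leq R/2.
\end{equation}
It follows that $\|r^{-1/2}\chi\calT\|_{H^{-m}}\leq C(\delta+R^{-2})$. From $\calT=\calL v+N(v)$ and \eqref{small} we also get $\|r^{-1/2}(1-\chi)\calT\|_{H^{-m}}\leq C\eps$. For $t>0$ the function $r^{-1/2}v$ belongs to $H^m$, since $u$ is smooth. We apply Lemmas~\ref{coer} and \ref{nonlin} to $\calL v=\calT-N(v)$ and absorb the nonlinear term, obtaining
\begin{equation}\label{weighted}
\|r^{-1/2}v\|_{H^m}\leq C(\delta+\eps).
\end{equation}

\emph{(4) The evolution of $\calM$.} Let $X=(1-\nu)\chi_R\Psi$. Then
\[
\frac d{dt}\calM=\la v,\calL X\ra+\la N(v),X\ra-\la\calS,X\ra-\la\partial_t\psi,\nu\,\Omega^n\chi_R\Psi\ra_*.
\]
The norms $\|rX\|_{W^{m,\infty}}$ and $\|r^2X\|_{H^m}$ are bounded uniformly in $\lambda$ and $R$. So the second term is $O(\delta^2+\eps^2)$ by Lemma~\ref{nonlin} and \eqref{weighted}, and the third is $O(R^{-2})$ by \eqref{S}. The fourth is $O(\lambda\delta)$, because $\|\nu\Psi\|_*\leq C\|\nu r\|_{L^2}$.

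For the first term, Lemma~\ref{comm} with $g=\chi_Rh$ gives $|\calL X-P_1(\chi_R\Psi)|\leq C\nu r$. By \eqref{Psi}, \eqref{split} and the rapid decay of $\Psi$,
\[
\la v,\calL X\ra=\calM-J(\lambda)+O(\lambda\eps+R^{-2}).
\]
Since $J(\lambda)>0$, we arrive at
\[
\frac d{dt}\calM\leq\calM+C_*(\delta^2+\eps^2).
\]
With \eqref{small} this gives $e^{-T_*}\calM(T_*)\leq-\eps/2+C_*\eps^2\leq-\eps/4$. That contradicts \eqref{lower} if $e^{T_*}>4C_1$.
\end{proof}

\section{The law for the resonant part}

We return to $m=2$ and the unit ball, with $\lambda(t)=2/\partial_r\psi(t,0)$ and $v=\psi-Q_\lambda$. Let $T<\infty$. By Propositions~\ref{static} and \ref{velocity} there is a number $\Lambda$, with $1\leq\Lambda\leq(1+\delta(0))e^{C(1+T)}$, such that
\begin{equation}\label{Lam}
\|\partial_t\psi\|_*\leq\Lambda,\qquad|v|+|v'|+|v''|\leq\Lambda r^2\qquad\text{on }[0,T).
\end{equation}
The function $1/\lambda$ is continuous and $\lambda\to0$. Replacing $\psi$ by $-\psi$ if necessary, we may assume that $\lambda>0$ near $T$.

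By Watson's lemma, Lemma~\ref{kernel} applies to $k(\xi)=\int_0^1e^{-\sigma|\xi|^4}(1-\sigma)^{-1/2}d\sigma$ on $\R^6$. With the corresponding $h$, put
\[
\Phi_\tau(r)=\tau^{-1/2}r^{-1}h(r\tau^{-1/4}),\qquad\tau>0.
\]
The Fourier transform of $\Phi_\tau/r$ is $\int_0^\tau e^{-(\tau-\sigma)|\xi|^4}\sigma^{-1/2}d\sigma$. So $\Phi_\tau/r$ solves the biharmonic heat equation away from the origin. By \eqref{lift} and scaling,
\begin{equation}\label{Phi}
P_1\Phi_\tau=-r^4\partial_\tau\Phi_\tau,\qquad\kappa:=2\la r^{-1},\Phi_\tau\ra_*\ \text{ is positive and independent of }\tau.
\end{equation}
Define
\[
G(t,\tau)=\la\pi-\psi(t),\chi\Phi_\tau\ra_*.
\]

\begin{proposition}\label{law}
Let $t_1\in[0,T)$ be such that $\Lambda(T-t_1)^{1/2}$ is below a small absolute constant. Then
\begin{equation}\label{rough}
0<\lambda(t)\leq C\Lambda(T-t)^{3/4}\qquad\text{on }[t_1,T).
\end{equation}
Moreover $\lambda(t)=c\,(T-t)+O((T-t)^{9/8})$ for some $c\geq0$, and
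\begin{equation}\label{const}
|G(t_1,T-t_1)|\leq C\Lambda^2(T-t_1)^{5/4},\qquad|\kappa c+\partial_\tau G(t_1,T-t_1)|\leq C\Lambda^2(T-t_1)^{1/4}.
\end{equation}
Here $C$ depends only on an upper bound for the energy.
\end{proposition}

\begin{proof}
\emph{(1) H\"older bounds.} If $|t-t'|^{1/4}\leq\rho\leq1$, then \eqref{Lam} gives
\begin{equation}\label{holder}
\|Q_{\lambda(t)}-Q_{\lambda(t')}\|_{L^2(\rho/2<r<\rho)}\leq C\Lambda(\rho^{-2}|t-t'|+\rho^2)\leq C\Lambda\rho^2.
\end{equation}
Take $\rho=(T-t)^{1/4}$ and let $t'\to T$, so that $Q_{\lambda(t')}\to\pi$. As $\Lambda\rho^2$ is small, we obtain \eqref{rough}. If $\rho\geq\max(\lambda(t),\lambda(t'))$, then \eqref{holder} also gives $|\lambda(t)-\lambda(t')|\leq C\Lambda\rho^3$.

\emph{(2) Almost conservation of $G$.} Let $\calR=(\partial_t-\partial_\tau)G$. We claim that for $t_1<t<T$, $\tau\leq T-t_1$ and $j=0,1,2$,
\begin{equation}\label{R}
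|\partial_\tau^j\calR(t,\tau)|\leq C\tau^{-j}\big(\lambda(t)^2\tau^{-5/4}+\Lambda^2\tau^{1/4}\big).
\end{equation}
Let $\Phi=\tau^j\partial_\tau^j\Phi_\tau$. It has the same form as $\Phi_\tau$, with another admissible function in place of $h$. Put $X=(1-\nu)\chi\Phi$. By \eqref{eq} and \eqref{Phi},
\[
\tau^j\partial_\tau^j\calR=-\la\partial_t\psi,\nu\chi\Phi\ra_*+\la v,\calL X-\chi P_1\Phi\ra+\la N(v),X\ra+\la\pi-Q_\lambda,\chi P_1\Phi\ra.
\]
Commuting $\chi$ with $P_1$ in the second term, or removing it from the fourth, costs $O(\tau^N)$ for every $N$. We bound the four terms up to such errors.

By \eqref{nu} we have $\|\nu\Phi\|_*\leq C\lambda\tau^{-1/2}$, so the first term is $O(\Lambda\lambda\tau^{-1/2})$.

For the second, apply Lemma~\ref{comm} with $g=r\chi\Phi$. We have $|v|\nu/r\leq\Lambda\lambda$, and $\|\partial_s^ig\|_{L^1}\leq C\tau^{-1/2}$ for $i\geq1$. This term is again $O(\Lambda\lambda\tau^{-1/2})$.

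For the third, \eqref{T2} shows that the second derivatives of $\calT-\psi''''$ with respect to $(\psi,\psi',\psi'')$ are $O(|\sn|+|\psi'|+|\psi''|)$. Hence $|N(v)|\leq C\Lambda^2r^4(\lambda/r+\Lambda r^2)$, and the term is $O(\Lambda^2\lambda+\Lambda^3\tau^{3/4})$.

For the fourth, \eqref{Phi} gives $\la r^{-1},P_1\Phi\ra=0$. We may therefore subtract $2\lambda/r$ from $\pi-Q_\lambda$. By \eqref{nu} and \eqref{Phi}, what remains is $O(\lambda^2\tau^{-5/4})$.

Since $\Lambda\tau^{1/2}\leq1$ and $2\Lambda\lambda\tau^{-1/2}\leq\lambda^2\tau^{-5/4}+\Lambda^2\tau^{1/4}$, we have proved \eqref{R}. Directly from \eqref{nu} and \eqref{Lam} we also get
\begin{equation}\label{Gl}
G(t,\tau)=\kappa\lambda(t)+O\big(\lambda(t)^2\tau^{-1/4}+\Lambda\tau^{3/4}\big).
\end{equation}

\emph{(3) Expansion at $T$.} Let $d>0$ be small, $t_0=T-d$ and $\tau_0=d^{3/2}$. In this step the $O$-terms may depend on the solution. We have
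\begin{equation}\label{char}
G(t_0-\tau_0,\tau_0)=G(t_1,t_0-t_1)+\int_{t_1}^{t_0-\tau_0}\calR(t,t_0-t)\,dt.
\end{equation}
By \eqref{Gl} and step (1) with $\rho=\tau_0^{1/4}$, the left side is $\kappa\lambda(t_0)+O(d^{9/8})$. By \eqref{rough} and \eqref{R}, the times $t\geq T-2d$ contribute $O(d^{3/2}\tau_0^{-1/4}+d^{5/4})=O(d^{9/8})$ to the integral. For $\frac12(T-t)\leq\tau\leq T-t$, the same two bounds give
\begin{equation}\label{R2}
|\partial_\tau^j\calR(t,\tau)|\leq C\Lambda^2(T-t)^{1/4-j}.
\end{equation}
For $t\leq T-2d$ we expand $\calR(t,t_0-t)$ to first order about $\tau=T-t$. By \eqref{R2}, the remainder contributes $O(d^{5/4})$, and so does the extension of the resulting integrals up to $T$. Since $G(t_1,\cdot)$ is smooth, \eqref{char} becomes
\[
\kappa\lambda(T-d)=b_0-b_1d+O(d^{9/8}),\qquad b_j=\partial_\tau^jG(t_1,T-t_1)+\int_{t_1}^T\partial_\tau^j\calR(t,T-t)\,dt.
\]
As $\lambda\to0$, we have $b_0=0$. Put $c=-b_1/\kappa$. Then \eqref{const} follows from \eqref{R2}.
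\end{proof}

\section{The proofs of Theorems~\ref{thm1}, \ref{thm2} and \ref{thm3}}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We may assume $a>\pi$ and $a_1\leq0$. Fix $t>0$, and let $\beta\leq0$ be a point where $\psi(t)$ attains its maximum. If $\beta=0$, then necessarily $a_1=0$. So in all cases $\psi'(\beta)=0$ and $\psi''(\beta)\leq0$. Proposition~\ref{static}(i) gives $a-\pi\leq C\delta(t)$, and the bound on $T$ follows from \eqref{diss}.

For the second assertion it suffices to treat $0<a<\pi$. The autonomous equation $\calT(\psi)=0$ has the exponents $\pm1,\pm3$ at $\psi=0$, and its local unstable manifold is a graph over $(\psi,\psi')$. Orbits in this manifold are $O(r)$ with all $s$-derivatives. They define weakly biharmonic $H^2$ maps near the origin, which are smooth by \cite{CWY}. After a dilation, Section 4 applies to them with $\delta=0$ and $H=0$.

Fix a small $\rho>0$. For $0\leq k\leq\sin\rho$, let $\psi_k$ be the orbit in this manifold with $(\psi,\psi')=(\rho,k)$ at $s=0$. For $k=\sin\rho$ it is a bubble. For $k<\sin\rho$ we have $w(0)<0$ and $p(0)<0$. By Lemma~\ref{invert} applied to $-\psi$, the function $z$ is negative somewhere in $s\leq0$. Lemma~\ref{max} then gives $z\leq-ce^{2s}$ for $s\geq0$, with some $c>0$.

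As long as $\psi'\geq0$, we have $p'=2\psi'z\leq0$. Hence $0<\psi<\pi$ and $\psi'<1$, and by \eqref{zeq} the solution cannot cease to exist. Since $\psi''\leq1-ce^{2s}$, the derivative $\psi'$ has a first zero $s_k\geq0$. There $\psi''=-3\sin\psi<0$, by \eqref{turn} and $z<0$. Thus $\psi_k(s_k)$ depends continuously on $k$. It equals $\rho$ for $k=0$, and it tends to $\pi$ as $k\to\sin\rho$ by continuous dependence. As $\rho$ is arbitrarily small, every $a\in(0,\pi)$ is attained. A dilation moves $s_k$ to the boundary.
\end{proof}

For the remaining proofs, fix $\vartheta\in C_c^\infty(0,\infty)$ with $\la\vartheta,\Psi\ra_*=1$. On the manifolds of Section 7 with $R=\eps^{-2}$, consider the data
\begin{equation}\label{data}
\psi_0=\pi-\chi(r/\varrho)\,(\pi-Q_{\alpha\eps})+\eps\vartheta,
\end{equation}
where $\varrho=1$ on the sphere and $\varrho=R$ on the ball. Since $0\leq\pi-Q_\lambda\leq2\lambda/r$, we have
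\[
\calM(0)\leq(C\alpha-1+o(1))\,\eps\qquad\text{as }\eps\to0.
\]
Hence there are $\alpha_0>0$ and $A_*$ such that the hypotheses of Proposition~\ref{criterion} hold for $0<\alpha<\alpha_0$ and small $\eps$. These hypotheses are open conditions.

\begin{proof}[Proof of Theorem~\ref{thm2}]
The assertions about an arbitrary solution follow from Propositions~\ref{static}, \ref{velocity} and \ref{law}. It remains to find data with $c>0$.

By Sard's theorem we can choose $\alpha\in(0,\alpha_0)$ such that $f(\tau)=\kappa\alpha-\la\vartheta,\Phi_\tau\ra_*$ has only simple zeros in $(0,\infty)$. Take \eqref{data} on the ball, and rescale to the unit ball. Then the energy is bounded uniformly in $\eps$, and
\[
\lambda(0)=\alpha\eps R^{-1},\qquad\delta(0)\leq C\eps R^2,\qquad T=\bar\tau R^{-4}\quad\text{with }\bar\tau\leq T_*.
\]
So $\Lambda\leq C\eps R^2$ and $\Lambda T^{1/2}\leq C\eps$, and Proposition~\ref{law} applies with $t_1=0$. By \eqref{rough} at $t=0$, the number $\bar\tau$ is bounded below by a positive constant independent of $\eps$. Scaling, \eqref{nu} and \eqref{Phi} give
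\[
G(0,T)=\eps R^{-1}\big(f(\bar\tau)+O(\eps)\big),\qquad\partial_\tau G(0,T)=\eps R^3\big(\partial_\tau f(\bar\tau)+O(\eps)\big).
\]
From \eqref{const} we infer
\[
f(\bar\tau)=O(\eps),\qquad\kappa c=-\eps R^3\big(\partial_\tau f(\bar\tau)+O(\eps)\big).
\]
Since $|f|+|\partial_\tau f|$ has a positive lower bound on compact subsets of $(0,\infty)$, we get $c\neq0$ for small $\eps$, and hence $c>0$. For such a fixed $\eps$, all the bounds on the data which we used persist under sufficiently small smooth perturbations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Take \eqref{data} on the sphere. The map has degree one, and
\[
E(u_0)\leq|S^{n-1}|\,\calE(\psi_0)\leq n!\,|S^n|+C\eps^2.
\]
Proposition~\ref{criterion} applies to it and to all nearby equivariant data. Rescaling to the unit sphere preserves the energy and gives $T\leq T_*\eps^{2n}$. Now take $\eps$ small.
\end{proof}

\end{document}
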